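\documentclass[11pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Af}{\mathbb{A}_{\mathbf f}}
\newcommand{\VV}{\mathbb{V}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\e}{\mathbf{e}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\mm}{\mathbf{m}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\OO}{\mathrm{O}}
\newcommand{\Mp}{\mathrm{Mp}}
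\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\FJ}{\mathrm{FJ}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\bs}{\backslash}

\title[Fourier expansions of all modular forms on $\SO(3,n+1)$]
{On explicit Fourier expansions of all modular forms on $\SO(3,n+1)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $V$ be any rational quadratic space of signature $(3,n+1)$ with $n\ge 3$. We prove that every modular form on the orthogonal group of $V$ in the sense of Pollack, of any weight $l\ge1$ and for any congruence subgroup, is the theta lift of a holomorphic elliptic modular form of weight $l+1-\frac n2$. We also determine the kernel of the lifting. Thus the Fourier expansion found by Kim and Yamauchi for the lifts of level one newforms is an instance of a formula which holds for all modular forms. Neither square-integrability nor Arthur's classification is needed.
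\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{intro}

Liftings of elliptic modular forms are among the few automorphic forms on groups of higher rank whose Fourier coefficients can be written down. Usually they span a small subspace, such as the Maass Spezialschar among Siegel modular forms of degree two. The aim of this paper is to show that on $\SO(3,n+1)$ they span everything, so that one formula gives the Fourier coefficients of all modular forms.

Let $(V,q)$ be a quadratic space over $\Q$ of signature $(3,n+1)$, $n\ge3$, and put $(x,y)=q(x+y)-q(x)-q(y)$. By Meyer's theorem we can split off two hyperbolic planes:
$$V=\Q e_1\oplus V'\oplus\Q e_1^*,\qquad V'=\Q e_2\oplus V''\oplus \Q e_2^*,$$
where $q(e_j)=q(e_j^*)=0$ and $(e_j,e_j^*)=1$. Pollack \cite{Po} introduced modular forms of weight $l\ge1$ on $\SO(V)$ and showed that they have expansions
\begin{equation}\label{FE}
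F=F_0+\sum_{0\ne\eta\in V',\ q(\eta)\ge0}a_F(\eta)\,\W_\eta ,
\end{equation}
where $\W_\eta$ is built from $K$-Bessel functions. Kim and Yamauchi \cite{KY} computed the numbers $a_F(\eta)$, up to an unspecified constant, under the following hypotheses: $\SO(V)$ splits at every prime (so $n\equiv2,3$ mod $8$), $l$ is even, $l>n+1$, and $F$ is the theta lift of a cuspidal Hecke eigenform on $\SL_2(\Z)$. We remove all of these hypotheses, including the hypothesis that $F$ is a lift.

Let $G=\Spin(V)$, and let $\cM_l$ be the space of modular forms of weight $l$ on $G(\R)$ of arbitrary congruence level (Definition \ref{def}). If $\varphi$ is an adelic modular form on $\SO(V)$ as in \cite{Po} or \cite{KY}, then $g_\infty\mapsto\varphi(g_{\mathbf f}g_\infty)$ lies in $\cM_l$ for every $g_{\mathbf f}$, so our results apply to $\varphi$. We write $\e(x)=e^{2\pi ix}$, and use the same symbol for the resulting character of $\Af/\widehat\Z=\Q/\Z$. The measure on $\Af$ gives $\widehat\Z$ volume one. Throughout,
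$$k=l+1-\frac n2 .$$
For an even lattice $L\subset V$, let $M_k(\rho_L)$ be the space of holomorphic modular forms of weight $k$ for the Weil representation on $\C[L^\vee/L]$. We write the components of $f\in M_k(\rho_L)$ as $f_\lambda(\tau)=\sum_{m\ge0}c(m,\lambda)\e(m\tau)$, and put $f_\lambda=0$ for $\lambda\notin L^\vee$. Then $\lambda\mapsto f_\lambda$ extends to a locally constant function on $V(\Af)$. The theta lift $\theta(f)$ is defined in Section \ref{Theta} by an integral which converges for all $f$.

\begin{theorem}\label{main}
Let $l\ge1$. Every $F\in\cM_l$ equals $\theta(f)$ for some even lattice $L\subset V$ and some $f\in M_k(\rho_L)$, and then
\begin{equation}\label{formula}
a_F(\eta)=\sum_{d\in\Q_{>0}}d^{\,l}\int_{\Af}c\Big(\frac{q(\eta)}{d^2},\ \frac\eta d+be_1\Big)\e(bd)\,db .
\end{equation}
Conversely, $\theta(f)\in\cM_l$ for all $L$ and all $f\in M_k(\rho_L)$.
\end{theorem}

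The right side of (\ref{formula}) is a finite sum. The constant term $F_0$ is given in Proposition \ref{lift}.

The next theorem describes all relations among the lifts. Let $M_k$ be the space of holomorphic elliptic modular forms of weight $k$ and arbitrary congruence level, with the theta multiplier if $k\notin\Z$. Let $\cS(V)$ be the Schwartz--Bruhat space of $V(\Af)$. The group $\SL_2(\Af)$ acts on $M_k\otimes\cS(V)$, and the $\SL_2(\widehat\Z)$-fixed vectors form the union of the spaces $M_k(\rho_L)$.

\begin{theorem}\label{iso}
For every $l\ge1$, the theta lift induces an isomorphism of $G(\Af)$-modules from the space of coinvariants
$$\big(M_k\otimes\cS(V)\big)_{\SL_2(\Af)}\ \xrightarrow{\ \sim\ }\ \cM_l .$$
\end{theorem}

For many lattices the correspondence preserves the level. Let $\Gamma_L\subset G(\Q)$ be the group which preserves $L$ and acts trivially on $L^\vee/L$. We write $\cM_l(\Gamma)$ for the $\Gamma$-invariant forms in $\cM_l$.

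\begin{theorem}\label{lattice}
Let $L=\Z e_1\oplus\Z e_2\oplus L''\oplus\Z e_2^*\oplus\Z e_1^*$, where $L''\subset V''$ is an even lattice which splits off a hyperbolic plane over $\Z$. Then $\theta:M_k(\rho_L)\to\cM_l(\Gamma_L)$ is bijective for every $l\ge1$, and
\begin{equation}\label{maass}
a_{\theta(f)}(\eta)=\sum_{d\in\Z_{>0},\ \eta/d\in L^\vee}d^{\,l}\,c\Big(\frac{q(\eta)}{d^2},\frac\eta d\Big).
\end{equation}
\end{theorem}

\begin{remark}
The groups in \cite{KY} come from the lattices $L''=H\oplus E_8(-1)^a$ and $H\oplus E_8(-1)^a\oplus A_1(-1)$, with $H$ the hyperbolic plane. In the first case Theorem \ref{lattice} identifies the whole space of level one forms with $M_k(\SL_2(\Z))$. If $f$ is a normalized cuspidal eigenform with Satake parameters $\alpha_p^{\pm1}$, then (\ref{maass}) factors, for $\eta\in L\cap V'$ with $q(\eta)>0$, as
$$q(\eta)^{\frac{k-1}2}\prod_p\ \sum_{j\ge0,\ \eta\in p^jL}p^{jn/2}\,\frac{\alpha_p^{r_p-2j+1}-\alpha_p^{-(r_p-2j+1)}}{\alpha_p-\alpha_p^{-1}},\qquad r_p=\mathrm{ord}_p\,q(\eta).$$
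This is the shape of the formula in \cite[Theorem 1.1]{KY}.
\end{remark}

Pollack \cite{Po} proved that Eisenstein series have algebraic Fourier coefficients when $4\mid n+2$ and $l>n+1$ is even. Part (2) below is a statement of this kind for all forms.

\begin{corollary}\label{cor}
Let $l\ge 1$.
\begin{enumerate}
\item $\cM_l\ne0$ if and only if $l\ge\frac n2-1$.
\item For each congruence subgroup $\Gamma$, the space $\cM_l(\Gamma)$ has a basis whose coefficients $a_F(\eta)$ are integers of a cyclotomic field. In the situation of Theorem \ref{lattice} they can be taken in $\Z$.
\end{enumerate}
\end{corollary}

We also show that there are no non-zero cusp forms if $V$ has Witt index three (Proposition \ref{nocusp}).

Let us compare these results with earlier work. Miyazaki and Saito \cite{MS} computed the Fourier expansion of $\theta(f)$ by the method of Borcherds \cite{Bo}, for cusp forms $f$ of weight greater than $\frac32$ and in general signature, and they studied its square-integrability. Section \ref{Theta} is a routine extension of their formula to all $f$. What is new is that there are no other modular forms, together with the description of the kernel. The closest converse results are those of Bergeron, Millson and Moeglin \cite{BMM} and of these authors with Z.~Li \cite{BLMM}. They deduce from Arthur's classification that cuspidal, or square-integrable, automorphic representations with certain cohomological components at infinity are theta lifts. In our setting this concerns square-integrable forms of weight $l\ge n+1$.

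The reason behind Theorem \ref{main} is that the stabilizer of $\eta$ in $\Spin(2,n)$ is non-compact and fixes $\W_\eta$. By strong approximation, $a_F(\eta)$ then depends only on local invariants of $\eta$. An invariance property of this kind was used by Piatetski-Shapiro \cite{PS} to characterize Saito--Kurokawa representations. We then compare $F$ with a lift of its first Fourier--Jacobi coefficient, as in the proof of the Saito--Kurokawa conjecture \cite{Za}; see \cite{JMNPR}, \cite{McGl} for this strategy on $\SO(4,4)$ at level one. At general level the two forms need not agree, but their difference is killed by a spectral projector for the center of a Heisenberg group. The use of such spectra comes from Howe's theory of rank (see \cite{Li}). It follows that the cokernel and the kernel in Theorem \ref{iso}, if non-zero, contain a vector fixed by some $G(\Q_p)$. We exclude this by means of constant terms and Jacquet modules respectively.

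Sections \ref{pre} and \ref{AF} fix notation and recall Pollack's theory. In Section \ref{Theta} we compute the expansion of the theta lift. Fourier--Jacobi coefficients are studied in Section \ref{FJsec} and constant terms in Section \ref{CT}. The main theorems are proved in Section \ref{proofs}. An archimedean integral is evaluated in the Appendix.

\section{Preliminaries}\label{pre}

\subsection{Parabolic subgroups and the Jacobi group}
Put $G'=\Spin(V')$. We describe elements of $G$ by their action on $V$. For $x\in V'$ let $\bn(x)$ be the Eichler transformation
$$e_1\mapsto e_1,\qquad v\mapsto v-(x,v)e_1\ \ (v\in V'),\qquad e_1^*\mapsto e_1^*+x-q(x)e_1 .$$
Define $\bn'(\xi)\in G'$ for $\xi\in V''$ in the same way, using $e_2,e_2^*$. For $t>0$ let $\mm(t)$ multiply $e_1,e_1^*$ by $t,t^{-1}$ and fix $V'$.

Let $P_j$ be the stabilizer of $\langle e_1,\dots,e_j\rangle$ and $U_j$ its unipotent radical. The index $j=3$ occurs only when $V''$ contains an isotropic vector $e_3$. The $P_j$ are the standard maximal $\Q$-parabolic subgroups. We have $U_1=\bn(V')$, and $U_2$ is a Heisenberg group with center $Z=\{\bn(se_2)\}$.

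Let $\ell:\SL_2\to G$ act by the standard representation in the basis $(e_1,-e_2)$, dually on $\langle e_1^*,e_2^*\rangle$, and trivially on $V''$. The Jacobi group $U_2\rtimes\ell(\SL_2)$ centralizes $Z$. With $T^b=\left(\begin{smallmatrix}1&b\\0&1\end{smallmatrix}\right)$ we have $\ell(T^b)=\bn(be_2^*)$. For $\alpha_1,\alpha_2\in V''$ put $u(\alpha_1,\alpha_2)=\bn(\alpha_1+\frac12(\alpha_1,\alpha_2)e_2)\,\bn'(-\alpha_2)$. Then
\begin{equation}\label{conj}
\ell(\gamma)u(\alpha_1,\alpha_2)\ell(\gamma)^{-1}=u(a\alpha_1+b\alpha_2,\,c\alpha_1+d\alpha_2),\qquad\gamma=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right).
\end{equation}

\subsection{Orbits and density}
We use three standard facts.
\begin{itemize}
\item[(B)] A closed subgroup of positive dimension of $G(\R)$ or $\SL_j(\R)$ which contains a lattice is the whole group. Indeed, its Lie algebra is an ideal, by Borel's density theorem.
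\item[(T)] An open non-compact subgroup of $G(\Q_p)$ is the whole group (Tits; see \cite{Pr}).
\item[(E)] Let $\Lambda$ be an even lattice over $\Z$ or $\Z_p$ which splits off two hyperbolic planes. Two primitive vectors of $\Lambda^\vee$ with the same norm and the same class modulo $\Lambda$ are conjugate under a product of integral Eichler transformations (Eichler's criterion; see \cite[Proposition 3.3]{GHS}).
\end{itemize}

\begin{lemma}\label{SA}
Let $\eta,\eta'\in V'$ be non-zero with $q(\eta)=q(\eta')\ge0$. Then $\eta'\in G'(\Q)\eta$. If $\eta'\in K'\eta$ for an open subgroup $K'$ of $G'(\Af)$, then $\eta'\in(G'(\Q)\cap K')\eta$.
\end{lemma}

\begin{proof}
The stabilizer $G'_\eta$ is the spin group of a space of signature $(1,n)$ if $q(\eta)>0$. If $q(\eta)=0$, it is the semidirect product of a vector group and the spin group of a space of signature $(1,n-1)$. Both spaces are indefinite of dimension at least three, so their rational spinor norms are surjective \cite[101:8]{OM}. Together with Witt's theorem this gives $\gamma_0\in G'(\Q)$ with $\gamma_0\eta=\eta'$. By strong approximation, $\gamma_0G'_\eta(\Q)$ is dense in $\gamma_0G'_\eta(\Af)$, and the latter set meets $K'$.
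\end{proof}

\subsection{The Weil representation}\label{weil}
Let $W$ be one of $V,V',V''$, of signature $(b^+,b^-)$. We identify $\cS(W)$ with the space of functions on $W$ which are supported on one lattice and periodic under another. The Weil representation $\rho$ of $\Mp_2(\Af)$ on $\cS(W)$ satisfies
$$\rho(T)\phi(x)=\e(q(x))\phi(x),\qquad\rho\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)\phi(x)=\e\big(\tfrac{b^--b^+}8\big)\int_{W(\Af)}\phi(x')\e(-(x,x'))\,dx'$$
with the self-dual measure. On $\C[\Lambda^\vee/\Lambda]$ these formulas define $\rho_\Lambda$.

Put $\cA(W)=M_k\otimes\cS(W)$. Since $2k\equiv\dim W$ mod $2$, the group $\SL_2(\Af)$ acts smoothly on $\cA(W)$. For $\gamma=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in\SL_2(\Z)$ the action is $(\gamma f)(\gamma\tau)=(c\tau+d)^k\rho(\gamma)f(\tau)$. On $\cA(V)$ the element $-1$ acts by $f_\lambda\mapsto(-1)^lf_{-\lambda}$, and $g\in G(\Af)$ acts by $(gf)_\lambda=f_{g^{-1}\lambda}$.

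For $f\in\cA(V)$ define partial Fourier transforms, with values in $\cA(V')$ and $\cA(V'')$, by
\begin{gather*}
\hat f(c,d)_v=\int_{\Af}f_{ae_1+v+ce_1^*}\,\e(ad)\,da,\\
\tilde f\left(\begin{smallmatrix}c'&d'\\c&d\end{smallmatrix}\right)_\xi=\int_{\Af}\hat f(c,d)_{ae_2+\xi+c'e_2^*}\,\e(ad')\,da .
\end{gather*}
These give the usual mixed models, in which
\begin{equation}\label{mixed}
\widehat{\gamma f}(w)=\gamma\cdot\hat f(w\gamma),\qquad\widetilde{\gamma f}(X)=\gamma\cdot\tilde f(X\gamma)\qquad(\gamma\in\SL_2(\Af)),
\end{equation}
and $\bn(se_2)$ multiplies $\tilde f(X)$ by $\e(-s\det X)$.

We also need the transformation law of theta series \cite[Theorem 4.1]{Bo}. Fix an orthogonal splitting $\lambda=\lambda_++\lambda_-$ of $W(\R)$ into a positive and a negative definite part. Let $p$ be a polynomial which is harmonic and homogeneous of degree $m^\pm$ in $\lambda_\pm$. For an even lattice $\Lambda\subset W$ and $\mu\in\Lambda^\vee/\Lambda$, let $\vartheta_\mu(\tau;\alpha_1,\alpha_2)$ be the series
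$$\sum_{\lambda\in\mu+\Lambda}p(\lambda+\alpha_2)\,\e\big(\tau q((\lambda+\alpha_2)_+)+\bar\tau q((\lambda+\alpha_2)_-)-(\lambda+\tfrac{\alpha_2}2,\alpha_1)\big).$$
Then, for $\gamma\in\SL_2(\Z)$ and $j=c\tau+d$,
\begin{equation}\label{thetalaw}
\vartheta(\gamma\tau;a\alpha_1+b\alpha_2,c\alpha_1+d\alpha_2)=j^{\frac{b^+}2+m^+}\,\bar j^{\frac{b^-}2+m^-}\rho(\gamma)\vartheta(\tau;\alpha_1,\alpha_2).
\end{equation}

\section{Modular forms on $G$}\label{AF}

Put $u_j=e_j+e_j^*$ for $j=1,2$, and fix $u_3\in V''(\R)$ with $q(u_3)=1$. Let $V_+$ be the span of the $u_j$, let $V_-=V_+^\perp$, and let $K_\infty\subset G(\R)$ be the stabilizer of $V_+$. Put
$$r(\lambda)^2=4q(\lambda_+)=\sum_{j=1}^3(\lambda,u_j)^2,\qquad\|\lambda\|^2=q(\lambda_+)-q(\lambda_-).$$
Let $\VV_l$ be the $(2l+1)$-dimensional representation of $\SO(V_+)$ on trace-free symmetric $l$-tensors. We view its elements as homogeneous polynomial functions of degree $l$ of an isotropic vector $z\in V_+\otimes\C$. Two values of $z$ will be used:
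$$z_0=u_2+iu_3,\qquad z_1=iu_1+u_2 .$$
The gradient of a $\VV_l$-valued function along $\mathfrak p=V_+\otimes V_-$ has values in $(\VV_{l+1}\oplus\VV_l\oplus\VV_{l-1})\otimes V_-$. Pollack's operator $D_l$ is the gradient followed by the projection to $(\VV_l\oplus\VV_{l-1})\otimes V_-$.

\begin{defin}\label{def}
$\cM_l$ is the space of smooth functions $F:G(\R)\to\VV_l$ of moderate growth which are left invariant under some congruence subgroup and satisfy $D_lF=0$ and $F(g\kappa)(z)=F(g)(\kappa z)$ for $\kappa\in K_\infty$.
\end{defin}

By strong approximation, the action $(\gamma F)(g)=F(\gamma^{-1}g)$ of $G(\Q)$ extends to a smooth action of $G(\Af)$ on $\cM_l$.

\begin{lemma}\label{radial}
There is a polynomial map $\mathcal P$ on $V(\R)$, harmonic and homogeneous of degree $l-1$ in $\lambda_+$ and linear in $\lambda_-$, with the following property. For every $\lambda$ and every smooth function $\psi$ of $r=r(g^{-1}\lambda)$,
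$$D_l\big[(g^{-1}\lambda,z)^l\psi(r)\big]=\mathcal P(g^{-1}\lambda)\big((2l+1)\psi(r)+r\psi'(r)\big).$$
\end{lemma}

\begin{proof}
Use the coordinates $x_j=(\lambda,u_j)$ on $V_+$. For a function $H$ on $V_+$, the gradient of $g\mapsto H((g^{-1}\lambda)_+)$ is a fixed multiple of $\nabla H\otimes(g^{-1}\lambda)_-$. The function $H_0=(x\cdot z)^l|x|^{-2l-1}$ is a multiple of the tensor $\nabla^l|x|^{-1}$. As $|x|^{-1}$ is harmonic, $\nabla H_0$ lies in $\VV_{l+1}$.

For $H=H_0\,r^{2l+1}\psi$, the projection of $\nabla H$ is therefore $r^{-2}((2l+1)\psi+r\psi')$ times the projection of $(x\cdot z)^l\otimes x$. The latter vanishes for isotropic $x\in\C^3$. So it is $r^2$ times an equivariant polynomial of degree $l-1$ with values in $\VV_l\oplus\VV_{l-1}$, and such a polynomial is harmonic.
\end{proof}

Put $\cK(\lambda)(z)=(\lambda,z)^lr(\lambda)^{-2l-1}$. For $0\ne\eta\in V'(\R)$ with $q(\eta)\ge0$ define
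$$\W_\eta(g)=c_l\int_\R\cK\big(g^{-1}(ae_1+\eta)\big)\e(-a)\,da,\qquad c_l=\frac{\Gamma(l+\frac12)}{2\pi^{l+1/2}} .$$
On the set $q(\lambda)\ge0$ we have $r(\lambda)\asymp\|\lambda\|$. Hence the integral and all its derivatives converge absolutely and have moderate growth. By Lemma \ref{radial}, $D_l\W_\eta=0$. A change of variables gives
\begin{equation}\label{Wlaw}
\W_\eta(\bn(x)\mm(t)g'g)=\e((\eta,x))\,t^{l+1}\,\W_{tg'^{-1}\eta}(g)\qquad(g'\in G'(\R)).
\end{equation}
The classical Fourier transform of $(a^2+r^2)^{-l-1/2}$ gives
\begin{equation}\label{top}
\W_\eta(1)(z_0)=(\upsilon/|\upsilon|)^lK_l(2\pi|\upsilon|)\ne0,\qquad\upsilon=(\eta,z_0),\quad|\upsilon|=r(\eta).
\end{equation}

\begin{theorem}[{\cite[Theorem 3.2.4, Corollary 3.2.5]{Po}}]\label{pollack}
Let $W:G(\R)\to\VV_l$ be $K_\infty$-equivariant and of moderate growth, with $D_lW=0$ and $W(\bn(x)g)=\e((\eta,x))W(g)$.
\begin{enumerate}
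\item If $q(\eta)<0$, then $W=0$.
\item If $\eta\ne0$ and $q(\eta)\ge0$, then $W$ is unique up to a scalar. The components of $W(\mm(t))$ are multiples of $t^{l+1}K_v(2\pi tr(\eta))$, $|v|\le l$.
\item If $\eta=0$, then $W(\mm(t)g')=\beta\,t^{l+1}(e_1,z)^l+t\,\Phi(g')$ with $\beta\in\C$. Only the two extreme components of $\Phi$ can be non-zero. They correspond to a holomorphic and an antiholomorphic function of weight $l$ on the tube domain of $G'(\R)$.
\end{enumerate}
\end{theorem}

This gives (\ref{FE}). By (\ref{top}), our $\W_\eta$ is the function $\W_{2\pi\eta}$ of \cite{Po}, \cite{KY}, up to the choice of coordinates on $\VV_l$ and on $U_1$. We write $\beta(F)$ for the constant $\beta$ attached to $F_0$.

The function $a_F$ is supported on a lattice. It has polynomial growth, as one sees by evaluating the Fourier integral at $\mm(1/r(\eta))$. By (\ref{Wlaw}),
\begin{equation}\label{alaw}
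a_{\gamma F}(\eta)=a_F(\gamma^{-1}\eta),\qquad a_{\bn(x)F}(\eta)=\e(-(\eta,x))\,a_F(\eta)
\end{equation}
for $\gamma\in G'(\Q)$ and $x\in V'(\Af)$.

\begin{lemma}\label{basic}
Let $F\in\cM_l$. If all $a_F(\eta)$ vanish, or if $F$ is fixed by some $G(\Q_p)$, then $F=0$. Moreover $\cM_l$ consists of automorphic forms and is an admissible $G(\Af)$-module.
\end{lemma}

\begin{proof}
A $K_\infty$-equivariant function which is left invariant under $U_1(\R)$ and a lattice is constant by (B). It is then zero, since $l\ge1$. This proves the first case, and the second follows from it by (\ref{alaw}).

An element $\Omega$ of the center of the enveloping algebra acts on $\W_\eta$ by a scalar, by Theorem \ref{pollack}(2). This scalar $\chi(\Omega)$ is independent of $\eta$, by (\ref{Wlaw}) when $q(\eta)>0$ and by continuity when $q(\eta)=0$. So $(\Omega-\chi(\Omega))F$ is left $U_1(\R)$-invariant, hence zero. Admissibility now follows from Harish-Chandra's finiteness theorem.
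\end{proof}

\section{Theta lifts and their Fourier expansions}\label{Theta}

Let $y=\mathrm{Im}\,\tau$, let $d\mu$ be the hyperbolic measure, and let $\mathcal F$ be the standard fundamental domain of $\SL_2(\Z)$. For $f\in M_k(\rho_L)$ put
\begin{gather*}
\varphi_\tau(\lambda)(z)=y^{l+\frac32}(\lambda,z)^le^{-\pi yr(\lambda)^2}\e(-\tau q(\lambda)),\qquad\Theta(\tau,g)=\sum_{\lambda\in V}f_\lambda(\tau)\varphi_\tau(g^{-1}\lambda),\\
\theta(f)(g)=\frac14\int_{\mathcal F}\Theta(\tau,g)\,d\mu(\tau).
\end{gather*}
By (\ref{thetalaw}), $\Theta$ is $\SL_2(\Z)$-invariant. We have $\varphi_\tau(\lambda)\ll y^{l+3/2}\|\lambda\|^le^{-2\pi y\|\lambda\|^2}$; in particular the term $\lambda=0$ vanishes. So the integral converges even if $f$ is not cuspidal, and defines a smooth function of moderate growth.

We extend $\theta$ to $\cA(V)$ by first averaging over $\SL_2(\widehat\Z)$. Up to a constant this is the adelic theta integral. Hence it is $\SL_2(\Af)$-invariant and $G(\Af)$-equivariant.

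\begin{prop}\label{lift}
Let $f\in M_k(\rho_L)$. Then $\theta(f)\in\cM_l(\Gamma_L)$, its coefficients are given by (\ref{formula}), and
\begin{equation}\label{beta}
\beta(\theta(f))=c_l\sum_{a\in\Q_{>0}}a^{-l-1}c(0,ae_1).
\end{equation}
The part $\Phi$ of its constant term is the theta lift of $\hat f(0,0)$ to $\SO(2,n)$.
\end{prop}

\begin{proof}
By Lemma \ref{radial}, $D_l\Theta=-4iy^2\,\partial\Xi/\partial\bar\tau$, where
$$\Xi=\sum_\lambda f_\lambda(\tau)\,y^{l+\frac12}\mathcal P(g^{-1}\lambda)e^{-\pi yr(g^{-1}\lambda)^2}\e(-\tau q(\lambda)).$$
By (\ref{thetalaw}) with $(m^+,m^-)=(l-1,1)$, the function $\Xi$ has weight two. It decays exponentially as $y\to\infty$, because $\mathcal P(0)=0$. Stokes' theorem gives $D_l\theta(f)=0$.

By (\ref{top}), the coefficients can be read off at $z=z_0$. Let $g=\bn(x)\mm(t)g'$, write $\lambda=ae_1+v+ce_1^*$, and apply Poisson summation in $a$. Since $(e_1,z_0)=0$, the Fourier integral is Gaussian. We obtain $\Theta(\tau,g)(z_0)=\sum_{w\in\Q^2}\Theta_w(\tau)$ with
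$$\Theta_{(c,d)}(\tau)=t\,y^{l+1}e^{-\pi t^2|c\tau+d|^2/y}\sum_\mu\hat f(c,d)_\mu(\tau)\,\overline{\vartheta_\mu(\tau;dx,-cx)}.$$
Here $\vartheta$ is formed with a sufficiently small lattice in $V'$, the splitting given by $g'$, and $\bar p(v)=(v,g'z_0)^l$. The term $w=0$ does not depend on $x$, and contributes $t$ times the theta lift of $\hat f(0,0)$.

By (\ref{mixed}) and (\ref{thetalaw}), $\Theta_w(\gamma\tau)=\Theta_{w\gamma}(\tau)$. So the remaining terms unfold to
$$\frac12\sum_{d>0}\int_{0\le\mathrm{Re}\,\tau\le1}\Theta_{(0,d)}(\tau)\,d\mu(\tau).$$
This converges absolutely, because of the factor $e^{-\pi t^2d^2/y}$ and because $p(0)=0$. Let $\hat c(d,v)$ be the coefficient of $\e(q(v)\tau)$ in $\hat f(0,d)_v$, and put $\upsilon=(v,g'z_0)$. The contribution of the pair $(d,v)$ is $\hat c(d,v)$ times
$$\e((dv,x))\,\frac{t\upsilon^l}2\int_0^\infty y^le^{-\pi t^2d^2/y-\pi y|\upsilon|^2}\frac{dy}y=d^{\,l}\,\W_{dv}(g)(z_0).$$
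This proves (\ref{formula}) and the assertion on $\Phi(g')(z_0)$. The other component of $\Phi$ is found in the same way from $\bar z_0$.

Finally, $\beta(\theta(f))(e_1,z)^l$ is the limit of $t^{-l-1}\theta(f)(\mm(t))$ as $t\to\infty$. We have $\|\mm(t)^{-1}\lambda\|^2=\frac12(a^2t^{-2}+c^2t^2)+\|v\|^2$. So the terms with $(v,c)\ne0$ contribute $O(t)$ to $\theta(f)(\mm(t))$. The same holds for the non-constant terms of the forms $f_{ae_1}$. What remains is
$$\frac14\sum_{a\ne0}c(0,ae_1)\,(e_1,z)^l\Big(\frac at\Big)^l\int_{\mathcal F}y^{l+\frac32}e^{-\pi ya^2/t^2}d\mu(\tau).$$
After division by $t^{l+1}$, dominated convergence allows us to replace $\mathcal F$ by the strip $|\mathrm{Re}\,\tau|\le\frac12$. Since $c(0,-\lambda)=(-1)^lc(0,\lambda)$, we get (\ref{beta}).
\end{proof}

\section{Fourier--Jacobi coefficients}\label{FJsec}

\subsection{The first Fourier--Jacobi coefficient}
For $F\in\cM_l$ and $s\in\Q^\times$ let
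$$F^{(s)}=\sum_{(\eta,e_2)=s}a_F(\eta)\W_\eta .$$
This is a Fourier coefficient of $F$ along $Z$. It is therefore left invariant under every rational element of the Jacobi group which fixes $F$. The vectors with $(\eta,e_2)=1$ are
$$\eta(m,\xi)=(m-q(\xi))e_2+\xi+e_2^*=\bn'(\xi)(me_2+e_2^*),\qquad m=q(\eta),\ \xi\in V''.$$
Define $\FJ(F)=(h_\xi)_{\xi\in V''}$ by $h_\xi(\tau)=\sum_{m\ge0}a_F(\eta(m,\xi))\e(m\tau)$. The next proposition is a version, for arbitrary $F$, of the computations in \cite[Sections 8 and 9]{KY}.

\begin{prop}\label{FJmod}
Let $F\in\cM_l$ be fixed by $\ell(\Gamma(N))$, $\bn(\Lambda)$ and $\bn'(\Lambda)$, where $\Lambda\subset V''$ is an even lattice. Then $\FJ(F)$ belongs to $\cA(V'')$, has values in $\C[\Lambda^\vee/\Lambda]$, and is fixed by $\Gamma(N)$.
\end{prop}

\begin{proof}
By (\ref{alaw}), $h=\FJ(F)$ has values in $\C[\Lambda^\vee/\Lambda]$. Its coefficients grow polynomially. So it is holomorphic, and holomorphy at the cusps will follow once we prove the transformation law.

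Let $g_\tau=T^{\mathrm{Re}\,\tau}\mathrm{diag}(y^{1/2},y^{-1/2})$, and let $\vartheta$ be the theta series of $\Lambda$ with $p=1$. Consider
$$J_\mu(\tau)=\int_{(V''(\R)/\Lambda)^2}F^{(1)}\big(u(\alpha_1,\alpha_2)\ell(g_\tau)\big)(z_1)\ \vartheta_\mu(\tau;\alpha_1,\alpha_2)\,d\alpha_1d\alpha_2 .$$
From (\ref{Wlaw}) we get
\begin{align*}
\W_{\eta(m,\xi)}(u(\alpha_1,\alpha_2)g)&=\e\big((\xi+\tfrac{\alpha_2}2,\alpha_1)\big)\,\W_{\eta(m,\xi+\alpha_2)}(g),\\
\W_{\eta(m,\xi)}(\ell(g_\tau))&=\e\big((m-q(\xi))\mathrm{Re}\,\tau\big)\,y^{\frac{l+1}2}\,\W_{\eta(my,\sqrt y\xi)}(1).
\end{align*}
The first formula shows that the integrand is periodic. The integral over $\alpha_1$ matches the term $\xi$ of $F^{(1)}$ with the term $\lambda=\xi$ of $\vartheta_\mu$. The integral over $\alpha_2$ then unfolds to $V''(\R)$. Up to a positive constant, $J_\mu(\tau)$ is thus
$$\sum_ma_F(\eta(m,\mu))\,\e(m\,\mathrm{Re}\,\tau)\,y^{\frac{l+1-n}2}\int_{V''(\R)}\W_{\eta(my,\xi)}(1)(z_1)\,e^{-2\pi\|\xi\|^2}d\xi .$$
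By Lemma \ref{integral}, $J(\tau)=C\,y^{(l+1-n)/2}h(\tau)$ with $C>0$.

Let $\gamma\in\Gamma(N)$ and $j=c\tau+d$. Then $\gamma g_\tau=g_{\gamma\tau}\kappa$ with $\kappa\in\SO(2)$ and $\ell(\kappa)z_1=(|j|/j)z_1$. The invariance of $F^{(1)}$ under $\ell(\gamma)$, together with (\ref{conj}) and (\ref{thetalaw}), gives
$$J(\gamma\tau)=(j/|j|)^l\,j^{\frac12}\,\bar j^{\frac{n-1}2}\rho(\gamma)J(\tau).$$
Hence $h(\gamma\tau)=j^k\rho(\gamma)h(\tau)$.
\end{proof}

Conversely, let $h\in\cA(V'')$ be fixed by $\Gamma(N)$. Define $f_h\in\cA(V)$ by
$$\tilde f_h(X)=\begin{cases}\gamma^{-1}h&\text{if $X\in M_2(\Z)$ and $X\equiv\gamma$ mod $N$ with $\gamma\in\SL_2(\Z)$},\\0&\text{otherwise.}\end{cases}$$
By (\ref{mixed}), $f_h$ is fixed by $\SL_2(\Z)$.

\begin{prop}\label{section}
We have $\FJ(\theta(f_h))=h$.
\end{prop}

\begin{proof}
Let $\eta=ae_2+\xi+e_2^*$ and $m=q(\eta)$. By Fourier inversion, the term $d$ of (\ref{formula}) is $d^{\,l}$ times the coefficient of $\e(m\tau/d^2)$ in
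$$\int_{\Af}\tilde f_h\left(\begin{smallmatrix}1/d&b\\0&d\end{smallmatrix}\right)_{\xi/d}\e(-ab/d)\,db .$$
The integrand vanishes unless $d=1$ and $b\in\widehat\Z$. For $d=1$ and $b\in\Z$ it equals $\e(-bm)h_\xi(\tau+b)$. The coefficient of $\e(m\tau)$ in this function is the same as in $h_\xi$.
\end{proof}

\subsection{Forms whose first coefficient vanishes}

\begin{lemma}\label{dense}
Let $F\in\cM_l$ be fixed by $\ell(\Gamma(N))$, let $s\in\Q^\times$, and let $d>1$ be an integer prime to $N$. Suppose that $N(\eta,e_2^*)\in d\Z$ whenever $(\eta,e_2)=s$ and $a_F(\eta)\ne0$. Then $F^{(s)}=0$.
\end{lemma}

\begin{proof}
The function $F^{(s)}$ is left invariant under $\ell(\Delta)$, where $\Delta$ is generated by $\Gamma(N)$ and $T^{N/d}$. If $\Delta$ were discrete, it would contain $\Gamma(N)$ with finite index, and its traces would be algebraic integers. But $T^{N/d}\left(\begin{smallmatrix}1&0\\N&1\end{smallmatrix}\right)$ has trace $2+N^2/d$. By (B), $\Delta$ is dense in $\SL_2(\R)$.

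So $F^{(s)}$ is invariant under $\ell(\SL_2(\R))$. It is also invariant under $u(\alpha,0)$ for $\alpha$ in a lattice. By (\ref{conj}) these elements generate a group containing $U_2(\R)$. Since $Z(\R)$ acts on $F^{(s)}$ by a non-trivial character, $F^{(s)}=0$.
\end{proof}

Fix an even lattice $L''\subset V''$, and put $L'=\Z e_2\oplus L''\oplus\Z e_2^*$ and $L=\Z e_1\oplus L'\oplus\Z e_1^*$. Let $S$ be a finite set of primes containing those which divide $2[L^\vee:L]$. Put $\Q_S=\prod_{p\in S}\Q_p$ and $R=\Z[1/p:p\in S]$. Let $K^S$ be the product over $p\notin S$ of the stabilizers of $L\otimes\Z_p$ in $G(\Q_p)$.

Let $\cA^S(W)$ consist of those $f\in\cA(W)$ which are supported on $(L\cap W)\otimes R$, periodic under $N(L\cap W)$ and fixed by $\Gamma(N)$, for some positive integer $N\in R^\times$. Thus $\cA^S(W)=M_k^S\otimes\cS(W(\Q_S))$, where $M_k^S\subset M_k$ is the subspace of forms whose level is a unit of $R$. If $F$ is fixed by $K^S$, then $\FJ(F)\in\cA^S(V'')$ by Proposition \ref{FJmod}. For $h\in\cA^S(V'')$ we form $f_h$ with $N\in R^\times$. Then $f_h\in\cA^S(V)$, and $\theta(f_h)$ is fixed by $K^S$.

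For a compact open set $B\subset\Q_S$, the operator
$$\epsilon_B=\int_{\Q_S}\Big(\int_B\e(sb)\,db\Big)\bn(se_2)\,ds$$
acts on any smooth $G(\Q_S)$-module. It is additive in $B$, and $\epsilon_B\epsilon_{B'}=\epsilon_{B\cap B'}$. On $\cM_l$ it multiplies $a_F(\eta)$ by $1_B((\eta,e_2))$. On $\cA^S(V)$ it multiplies $\tilde f(X)$ by $1_B(\det X)$.

\begin{prop}\label{key}
Let $F\in\cM_l$ be fixed by $K^S$, and suppose $\FJ(F)=0$. Then $\epsilon_BF=0$ for some compact open neighborhood $B$ of $1$ in $\Q_S$.
\end{prop}

\begin{proof}
The coefficients of a $K^S$-fixed form are supported on $L'\otimes R$. The \emph{content} of a non-zero $\eta\in L'\otimes R$ is the largest integer $d$, prime to $S$, with $\eta\in d(L'\otimes R)$. For $p\notin S$ the lattice $L'\otimes\Z_p$ is unimodular of rank at least five, so (E) applies to it. Hence two vectors with the same norm and the same content are conjugate under $K^S\cap G'(\Af)$ at the places outside $S$.

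Choose $B\subset\Q_S^\times$ so small that, for $s\in B$, the map $e_2\mapsto se_2$, $e_2^*\mapsto s^{-1}e_2^*$ lifts to an element of $G'(\Q_S)$ which fixes $F$. Let $\eta=ae_2+\xi+se_2^*$ have content one, with $s\in B$ and $q(\eta)\ge0$. Put $\eta'=ase_2+\xi+e_2^*$. Then $\eta$ and $\eta'$ are conjugate under the stabilizer of $F$ in $G'(\Af)$. By Lemma \ref{SA} and (\ref{alaw}), $a_F(\eta)=a_F(\eta')=0$. Thus the $K^S$-fixed form $F'=\epsilon_BF$ has no non-zero coefficient of content one.

Suppose $F'\ne0$. Choose $\eta$ with $a_{F'}(\eta)\ne0$ and with minimal content $d$; then $d>1$. By Lemma \ref{SA} there is $\gamma\in G'(\Q)\cap G(\Q_S)K^S$ with $\gamma\eta=d(me_2+e_2^*)$, where $m=q(\eta)/d^2$. The form $F''=\gamma F'$ is fixed by $K^S$, has the same minimal content, and satisfies $F''^{(d)}\ne0$. It is fixed by $\ell(\Gamma(N))$ for some $N\in R^\times$.

Every index $\eta_1$ occurring in $F''^{(d)}$ has content dividing $d$, hence equal to $d$. Therefore $N(\eta_1,e_2^*)\in\Z\cap dR=d\Z$. This contradicts Lemma \ref{dense}.
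\end{proof}

\begin{lemma}\label{spectrum}
Let $\mathcal Q\ne0$ be a smooth $G(\Q_S)$-module. Suppose that each vector is killed by $\epsilon_B$ for some compact open neighborhood $B$ of $1$. Then, for some $p\in S$, there is a non-zero vector fixed by $G(\Q_p)$.
\end{lemma}

\begin{proof}
Since $\dim V''\ge3$, the spinor norm of $V''(\Q_p)$ is surjective \cite[91:6]{OM}. So for every $s\in\Q_S^\times$ there is $g\in G(\Q_S)$ with $ge_1=se_1$ and $ge_2=e_2$. Conjugating by these elements, we see that the hypothesis holds at every point of $\Q_S^\times$ in place of $1$. By compactness, $\epsilon_B=0$ on $\mathcal Q$ for all compact open $B\subset\Q_S^\times$.

If a vector $v$ is not fixed by $Z(\Q_p)$, then $\epsilon_{B_p}v\ne0$ for some compact open $B_p\subset\Q_p^\times$, where $\epsilon_{B_p}$ is the analogous operator at $p$. Suppose that no non-zero vector is fixed by any $Z(\Q_p)$, $p\in S$. Applying this remark at each $p$ in turn, we get $\epsilon_B\ne0$ for $B=\prod_pB_p$, a contradiction. So some $v\ne0$ is fixed by some $Z(\Q_p)$. By (T) it is fixed by $G(\Q_p)$.
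\end{proof}

\section{Constant terms}\label{CT}

The first summand of $F_0$ in Theorem \ref{pollack}(3) is $\beta(F)\cK(g^{-1}e_1)$. So if $\gamma\in P_1(\Q)$ and $\gamma e_1=a^{-1}e_1$, then $\beta(\gamma F)=a^l|a|\beta(F)$. The stabilizer $G'\ltimes U_1$ of $e_1$ satisfies strong approximation. Hence we can define a function $\beta_F$ on the adelic cone $G(\Af)e_1$ by $\beta_F(g^{-1}e_1)=\beta(gF)$. We obtain an equivariant map
$$\cM_l\longrightarrow I=\bigoplus_\chi I_\chi,\qquad F\longmapsto\beta_F .$$
Here $\chi$ runs over the characters of $\widehat\Z^\times$ with $\chi(-1)=(-1)^l$. The space $I_\chi$ consists of the smooth functions $b$ on the cone with $b(auv)=a^{l+1}\chi(u)b(v)$ for $a\in\Q_{>0}$ and $u\in\widehat\Z^\times$. Let $\cM_l^0$ be the kernel of this map, and let $\cL\subset\cM_l$ be the image of $\theta$.

\begin{prop}\label{L2}
Every $F\in\cM_l^0$ is square-integrable.
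\end{prop}

\begin{proof}
Let $F_{U_j}$ be the constant term along $U_j$. We first show that $a_F(\eta)=0$ for isotropic $\eta$. The function $F_{U_2}$ is the sum of $\sum_{d\ne0}a_F(de_2)\W_{de_2}$ and of the constant term of $F_0$ along $\bn'(V'')$. A holomorphic function on the tube domain which is invariant under real translations is constant. So, by Theorem \ref{pollack}(3), the second summand equals $y^{(1-l)/2}$ times a constant vector at $\ell(g_\tau)$. Each $\W_{de_2}\circ\ell$ is an integral of left translates of $\gamma\mapsto\cK(\ell(\gamma)^{-1}e_1)$, and this function equals $y^{(1+l)/2}\cK(e_1)$ at $g_\tau$.

It follows that $\phi=F_{U_2}\circ\ell$ is an automorphic form on $\SL_2(\R)$ with Laplace eigenvalue $(1-l^2)/4$, and that it is bounded near the cusp $\infty$. The same argument applies to $\ell(\gamma)F$ for $\gamma\in\SL_2(\Q)$, so $\phi$ is bounded, hence square-integrable. The irreducible unitary representations with this eigenvalue are the discrete series with extreme weights $\pm(l+1)$, and the trivial representation if $l=1$. The weights of $\phi$ lie in $[-l,l]$. So $\phi$ is constant, and $a_F(de_2)=0$. Since $\cM_l^0$ is stable under $G'(\Q)$, Lemma \ref{SA} gives $a_F(\eta)=0$ for all isotropic $\eta$.

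Only indices $\eta\in\langle e_2,\dots,e_j\rangle$ can contribute to $F_{U_j}$, and they are isotropic. So $F_{U_j}$ is the constant term of $F_0$ along $U_j\cap G'$. In particular it is left $U_1(\R)$-invariant, and $F_{U_j}(\mm(t)g)=tF_{U_j}(g)$. By (B) it is left invariant under the subgroup $\SL_j(\R)$ of the Levi factor. Hence the central element which multiplies $e_1,\dots,e_j$ by $t>0$ acts on $F_{U_j}$ by $t^j$. The value of $\delta_{P_j}^{1/2}$ at this element is $t^{j(n+3-j)/2}$, and $(n+3-j)/2>1$. So all normalized exponents of $F$ and its translates along maximal parabolic subgroups are negative. Langlands' criterion \cite[Lemma I.4.11]{MW} says that such a form is square-integrable.
\end{proof}

\begin{lemma}\label{eis}
Let $I'\subset I$ be the image of $\cL$. Then $I/I'$ has no non-zero vector fixed by $G(\Q_p)$, for any $p$.
\end{lemma}

\begin{proof}
Let $\nu$ be the character of $P_1$ on $e_1$. As a $G(\Q_p)$-module, $I$ is a direct sum of normalized induced representations $\Ind_{P_1}^G(\chi_p|\cdot|^{l-n/2}\circ\nu)$ with $\chi_p$ unitary. The trivial representation is a quotient of $\Ind_{P_1}^G|\nu|^{n/2+1}$. The cuspidal support is unique up to the Weyl group. Comparing the lengths of the real exponents, we see that the trivial representation can be a subquotient of $I$ only if $|l-\frac n2|=\frac n2+1$, that is, $l=n+1$.

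If $l=n+1$, then $k>2$, and we show that $I'=I$. Let $b\in I_\chi$. Every point of the cone is a positive rational multiple of a primitive vector $v\in L\otimes\widehat\Z$. Choose a multiple $N$ of the conductor of $\chi$ such that, for primitive $v$ on the cone, $b(v)$ depends only on $v$ mod $N$. Let $\phi$ be the function on $L/NL$ which equals $b$ on the classes of these vectors and vanishes on the other classes. Extend it by zero to an element of $\cS(V)$.

The constant function $\phi$ is fixed by $T$ and by $-1$. So the Eisenstein series $f=\frac12\sum_{\gamma\in\SL_2(\Z)/\langle T\rangle}\gamma\phi$ converges, lies in $M_k(\rho_{NL})$, and has constant term $\phi$. By (\ref{beta}), for primitive $v$,
$$\beta_{\theta(f)}(v)=c_l\sum_{a\in\Q_{>0}}a^{-l-1}\phi(av)=c_l\sum_{a\ge1,\ (a,N)=1}\chi(a)a^{-l-1}\cdot b(v).$$
The last sum is a convergent Euler product, hence non-zero. So $b\in I'$.
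\end{proof}

\section{Proofs of the main theorems}\label{proofs}

\subsection{Proof of Theorem \ref{main}}
By Proposition \ref{lift}, it remains to prove that $\cL=\cM_l$. Suppose not, and choose $S$ with $\mathcal Q=(\cM_l/\cL)^{K^S}\ne0$. Each class in $\mathcal Q$ contains a $K^S$-fixed form $F$. With $h=\FJ(F)$, the same class contains $F-\theta(f_h)$. By Propositions \ref{section} and \ref{key}, this form is killed by $\epsilon_B$ for some neighborhood $B$ of $1$. Lemma \ref{spectrum} now gives a prime $p$ and a form $F\notin\cL$ such that
$$gF-F\in\cL\qquad\text{for all }g\in G(\Q_p).$$

By Lemma \ref{eis}, $\beta_F\in I'$. After subtracting an element of $\cL$ we may assume that $F\in\cM_l^0$. The module $\cM_l^0$ is admissible, and it is unitary by Proposition \ref{L2}. So it is the direct sum of $\cL\cap\cM_l^0$ and the orthogonal complement of this submodule. The component of $F$ in the complement is fixed by $G(\Q_p)$, so it vanishes by Lemma \ref{basic}. Thus $F\in\cL$, a contradiction.\qed

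\subsection{Proof of Theorem \ref{iso}}
The map is surjective by Theorem \ref{main}. We may assume $k\ge0$, as otherwise $M_k=0$. Since $\cA(V)=\bigcup_S\cA^S(V)$, it suffices to show that $\theta$ is injective on $\mathcal N=\cA^S(V)_{\SL_2(\Q_S)}$ for each $S$. Let $\mathcal Q\subset\mathcal N$ be the kernel.

\emph{Step 1: $\mathcal Q$ satisfies the hypothesis of Lemma \ref{spectrum}.}
Let $f\in\cA^S(V)$ with $\theta(f)=0$. View $\tilde f$ as a locally constant, compactly supported function $M_2(\Q_S)\to\cA^S(V'')$. For functions on $\{\det X=1\}$, the substitution $\tilde f(X)\mapsto X\cdot\tilde f(X)$ turns the action (\ref{mixed}) into right translation. So the coinvariants of the space of these functions are identified with $\cA^S(V'')$ by
\begin{equation}\label{stalk}
\tilde f\longmapsto h=\int_{\SL_2(\Q_S)}X\cdot\tilde f(X)\,dX,
\end{equation}
where $\prod_{p\in S}\SL_2(\Z_p)$ has volume one. The functions $\tilde f$ and $\tilde f_h$ have the same image $h$. Hence the class of $f-f_h$ in $\mathcal N$ is represented by a function which vanishes on $\{\det X=1\}$. So it is killed by $\epsilon_B$ for a small neighborhood $B$ of $1$. Then $\epsilon_B\theta(f_h)=0$, and Proposition \ref{section} gives $h=0$. Thus $\epsilon_Bf=0$ in $\mathcal N$.

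\emph{Step 2: $\mathcal N$ has no non-zero $G(\Q_p)$-fixed vector for $p\in S$.}
For a smooth representation $\pi$ of $\Mp_2(\Q_p)$, genuine exactly when $n$ is odd, put $\Theta_p(\pi)=(\pi\otimes\cS(V(\Q_p)))_{\SL_2(\Q_p)}$. This is a representation of $\OO(V)(\Q_p)$. Taking coinvariants first at the other primes of $S$, we find that $\mathcal N=\Theta_p(\pi)$, where $\pi$ is a quotient of a direct sum of copies of $M_k^S$. In particular $\pi$ is a union of modules of finite length.

Write $\mathrm{Jac}$ for the normalized Jacquet module, along the Borel subgroup of $\Mp_2$ or along $P_1$. Kudla's filtration \cite[Theorem 2.8]{Ku} gives an exact sequence of $\mathrm{GL}_1\times\OO(V')$-modules
\begin{equation}\label{kudla}
\mathrm{Jac}(\pi)\longrightarrow\mathrm{Jac}(\Theta_p(\pi))\longrightarrow|t|^{-n/2}\boxtimes\big(\pi\otimes\cS(V'(\Q_p))\big)_{\SL_2(\Q_p)}\longrightarrow0 .
\end{equation}
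On the first term $\OO(V')$ acts trivially, and $\mathrm{GL}_1$ acts through the diagonal torus of $\Mp_2$, twisted by a fixed unitary character.

Suppose that $\Theta_p(\pi)$ has a non-zero $G(\Q_p)$-fixed vector. Then it contains a character of $\OO(V)(\Q_p)$ which factors through the determinant and the spinor norm. On the Jacquet module of this character, $\mathrm{GL}_1$ acts with absolute value $|t|^{-n/2-1}$. So this Jacquet module lies in the image of the first term of (\ref{kudla}). The character is therefore trivial on $\OO(V')(\Q_p)$, hence trivial. Moreover $\mathrm{Jac}(\pi)$ has as a subquotient the torus character $\mu_0$ which corresponds to $|t|^{-n/2-1}$.

The irreducible subquotients of $\pi$ are subquotients of $M_k$. Those which come from cusp forms are unitary, so their exponents have real part in $[-1,1]$. The constant term embeds the quotient of $M_k$ by the cusp forms in a sum of principal series, whose exponents have real part $\pm(k-1)$. So $|k-1|=\frac n2+1$, and $k=\frac n2+2$.

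In this weight $M_k$ is the direct sum of the cusp forms and the Eisenstein series, and the principal series in question are irreducible. Hence $\pi$ is semisimple. We may therefore assume that $\pi$ is the unique irreducible principal series $\pi_0$ whose Jacquet module contains $\mu_0$. As $\mu_0$ occurs there only once, (\ref{kudla}) shows that the trivial representation occurs exactly once as a subquotient of $\Theta_p(\pi_0)$.

On the other hand, $\phi\mapsto(\gamma\mapsto\rho(\gamma)\phi(0))$ is an $\OO(V)$-invariant map from $\cS(V(\Q_p))$ onto an irreducible principal series, of exponent $\frac12\dim V-1=\frac n2+1$. If $\pi_1$ is the contragredient of the latter, then $\Theta_p(\pi_1)$ has a trivial quotient, and so $\pi_1=\pi_0$ by (\ref{kudla}). The trivial representation is thus both a submodule and a quotient of $\Theta_p(\pi_0)$. As it occurs only once, it is a direct summand. The complement is non-zero, because by the local version of (\ref{stalk}) the group $Z(\Q_p)$ acts by a non-trivial character on the quotient $\pi_0\otimes\cS(V''(\Q_p))$. But $\Theta_p(\pi_0)$ is the big theta lift of $\pi_0^\vee$. It has finite length \cite{Ku}, and it has a unique irreducible quotient by Howe duality \cite{GT}. This contradiction proves Step 2.

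By Lemma \ref{spectrum}, $\mathcal Q=0$.\qed

\subsection{Proof of Theorem \ref{lattice}}
For this lattice (\ref{formula}) reduces to (\ref{maass}). Identify $L^\vee/L$ with $L''^\vee/L''$. By Proposition \ref{FJmod}, $\FJ$ maps $\cM_l(\Gamma_L)$ to $M_k(\rho_L)$. By (\ref{maass}), $\FJ\circ\theta$ is the identity. So it suffices to show that $\FJ$ is injective.

Suppose that $F\ne0$ and $\FJ(F)=0$. Choose $d\ge1$ minimal such that $a_F(d\eta_0)\ne0$ for some primitive $\eta_0\in L'^\vee$. By (E) we may assume that $\eta_0=\eta(m,\xi)$. Then $F^{(d)}\ne0$, and so $d>1$. By minimality, every index occurring in $F^{(d)}$ lies in $dL'^\vee$. This contradicts Lemma \ref{dense} with $N=1$.\qed

\subsection{Proof of Corollary \ref{cor}}
If $k<0$, then $M_k=0$, so $\cM_l=0$ by Theorem \ref{main}. If $k\ge0$, then $\cA(V'')\ne0$, so $\cM_l\ne0$ by Proposition \ref{section}.

By \cite[Theorem 5.6]{McGr}, each $M_k(\rho_L)$ has a basis with integral Fourier coefficients. The average of such a form over its finite $\Gamma$-orbit has rational coefficients with bounded denominators. By Theorem \ref{main}, the lifts of these averages span $\cM_l(\Gamma)$, which is finite-dimensional. For a fixed $f$, the numbers $d$ in (\ref{formula}) lie in a lattice, and the values $\e(bd)$ are roots of unity of bounded order. This gives the first assertion of (2). The second follows from Theorem \ref{lattice}.\qed

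\subsection{Cusp forms}
The lifts in \cite{KY} are shown there to be non-cuspidal. This is a general phenomenon.

\begin{prop}\label{nocusp}
Suppose that $V$ has Witt index three, which is automatic for $n\ge5$. Then every non-zero $F\in\cM_l$ is unbounded. In particular $F$ is not a cusp form.
\end{prop}

\begin{proof}
Let $a_F(\eta)\ne0$. As $V'$ has Witt index two, there is a hyperbolic pair $e,e^*\in V'$ orthogonal to $\eta$. Apply the Eichler transformations attached to $e$ which fix $F$. They show that $a_F(\eta+jbe)=a_F(\eta)$ for some $b\ne0$ and all $j\in\Z$. Let $g_t\in G'(\R)$ multiply $e,e^*$ by $t,t^{-1}$ and fix their orthogonal complement. For each $j$ we have $\W_{\eta+jbe}(g_t)\to\W_\eta(1)\ne0$ as $t\to\infty$. By Bessel's inequality, the mean square of $x\mapsto F(\bn(x)g_t)$ tends to infinity.
\end{proof}

\section{Appendix}

The following lemma was used in Proposition \ref{FJmod}. It is a variant of the Bessel integral in \cite[Theorem A.1]{Po2} and in the appendix of \cite{KY}. We give a proof by the mean value property, which also shows that the constant is positive.

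\begin{lemma}\label{integral}
There is a constant $C>0$ such that, for all real $m\ge0$,
$$\int_{V''(\R)}\W_{\eta(m,\xi)}(1)(z_1)\,e^{-2\pi\|\xi\|^2}d\xi=Ce^{-2\pi m}.$$
\end{lemma}

\begin{proof}
Insert the definition of $\W$; the resulting integral converges absolutely. Write $\xi=su_3+\xi_-$, and put $Y_0=1+m-q(\xi_-)>0$ and $b=Y_0-s^2$. The pairings of $ae_1+\eta(m,\xi)$ with $u_1,u_2,u_3$ are $a,b,2s$. With $w=b-ia$ we have $\e(-a)e^{-2\pi s^2}=e^{-2\pi Y_0}e^{2\pi w}$. So the integral is a positive multiple of
$$e^{-2\pi m}\int e^{4\pi q(\xi_-)}A(Y_0)\,d\xi_-,\qquad A(Y_0)=\iint_{\R^2}\frac{\bar w^{\,l}e^{2\pi w}}{(|w|^2+4s^2)^{l+1/2}}\,da\,ds .$$
It suffices to show that $A(Y_0)$ is positive and independent of $Y_0$.

Put $Y=s^2=Y_0-\mathrm{Re}\,w$ and $\sigma=|w|^2/Y$. Taking $b$ as a variable in place of $s$, and using $\bar w=\sigma Y/w$, we get
$$A(Y_0)=\iint_{\mathrm{Re}\,w<Y_0}\frac{\sigma^l}{(\sigma+4)^{l+1/2}}\ \frac{e^{2\pi w}}{w^l}\ \frac{da\,db}Y .$$
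The level sets of $\sigma$ are the circles $w=-\frac\sigma2+\varrho e^{i\omega}$ with $\varrho^2=\sigma Y_0+\sigma^2/4$. In these coordinates $da\,db/Y=\frac12d\sigma\,d\omega$.

Each circle encloses $0$. So the principal part of $e^{2\pi w}/w^l$ has mean zero on it, being holomorphic outside the circle and zero at infinity. The mean of the regular part is its value at the center, namely
$$\sum_{j\ge l}\frac{(2\pi)^j}{j!}\Big(-\frac\sigma2\Big)^{j-l}=\frac{(2\pi)^l}{(l-1)!}\int_0^1(1-x)^{l-1}e^{-\pi\sigma x}\,dx .$$
This is positive and does not depend on $Y_0$. Integrating over $\sigma$ proves the lemma.
\end{proof}

\end{document}
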